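# Local homogeneity on compact manifolds: Gromov's open orbit and the Biswas–Dumitrescu conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed real-analytic pseudo-Riemannian manifold whose local isometries have an open dense orbit but are not transitive. We prove that this cannot happen for a unimodular rigid holomorphic geometric structure on a compact complex manifold. We also construct a holomorphic Riemannian metric on a compact complex manifold that is nowhere locally homogeneous. This disproves a conjecture of Biswas and Dumitrescu, which we prove for rigid structures in algebraic dimension zero.

## 1. Introduction

Guillot and Sánchez Godinez [GS] classified the locally homogeneous affine connections on compact orientable surfaces. Classifications of this kind require homogeneity at every point. Gromov's open-dense theorem [Gr] gives less: if the local isometries of a rigid geometric structure have a dense orbit, then that orbit is open. We consider two problems about when local homogeneity is forced everywhere.

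**Problem 1.** On a closed manifold with an analytic rigid structure that includes a volume form, such as a metric, must an open dense orbit be the whole manifold?

The question of the size of this orbit goes back to D'Ambra and Gromov [DAG, 7.3.C]; see also [BFM, §1.4]. The answer was known to be positive for:

- Riemannian metrics [PTV];
- Lorentz metrics in dimension three [D2, DM];
- complete Lorentz metrics with semisimple Killing algebra and acyclic universal cover [Me];
- unimodular connections on surfaces [D3], where the higher-dimensional question is raised.

Frances [Fr] treated smooth closed Lorentz three-manifolds whose isometry group has a dense orbit. Without a volume form, Dumitrescu and Guillot [DG] found counterexamples among connections on the two-torus.

**Problem 2.** Is every holomorphic Riemannian metric on a compact complex manifold locally homogeneous?

This holds for Kähler manifolds [IKO] and in dimension three [D1]. Biswas and Dumitrescu conjectured it in general, as part of the conjecture that holomorphic geometric structures of affine type are locally homogeneous when the canonical bundle is trivial [BD1, BD2]. In algebraic dimension zero, local homogeneity was known on an open dense set [D4].

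We answer Problem 1 over both $\mathbb R$ and $\mathbb C$, and we answer Problem 2. Manifolds in the following statements are connected.

**Theorem A.** *There is a closed real-analytic pseudo-Riemannian manifold of dimension 41 whose local isometries have an open dense orbit, the complement of which is a nonempty submanifold of codimension two.*

**Theorem B.** *There is a compact complex manifold with a holomorphic Riemannian metric that is not locally homogeneous.*

**Theorem C.** *Let $M$ be a compact complex $n$-manifold with a rigid holomorphic geometric structure $\phi$ of algebraic type and a holomorphic $n$-form $\omega\not\equiv0$. If the local Killing fields of $(\phi,\omega)$ span the tangent space at one point, then they do so at every point.*

A holomorphic Riemannian metric has a volume form on a cover of degree at most two. By Theorem C, such a metric on a compact manifold is locally homogeneous either everywhere or on no open set. In particular, the metric of Theorem B is nowhere locally homogeneous. Applying [D4] to $(\phi,\omega)$ also gives:

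**Corollary.** *Let $M$ be a compact complex manifold of algebraic dimension zero with torsion canonical bundle. Every rigid holomorphic geometric structure of algebraic type on $M$ is locally homogeneous. In particular, Problem 2 has a positive answer in algebraic dimension zero.*

We have not tried to minimize dimensions. Theorem A concerns local isometries. It does not decide the real question under the stronger hypothesis that the *global* isometry group has a dense orbit.

## 2. Two general constructions

In this section $\Bbbk=\mathbb R$ or $\mathbb C$, and all objects are $\Bbbk$-analytic. A *metric* is pseudo-Riemannian or holomorphic Riemannian accordingly.

### From connections to metrics

**Lemma 1.** *Let $S\subset GL_n(\Bbbk)$ be a Lie subgroup, embedded in a connected Lie group $D$ that has a cocompact lattice $\Delta$. Suppose that $\Bbbk^n\oplus\mathfrak d$ has an $S$-invariant nondegenerate quadratic form. Let $Y$ be a compact $n$-manifold with an $S$-structure $F\to Y$ and a connection on $F$.*

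*Then the compact bundle $M=F\times_S(D/\Delta)$ has a metric with the following properties. Local automorphisms of $F$ and its connection lift to local isometries of $M$. The local isometries covering the identity of $Y$ are transitive on each fibre.*

*Proof.* The connection splits the tangent bundle of $Q=F\times_SD$. At a point $[p,d]$, identify the horizontal space with $\Bbbk^n$ using the frame $p$, and identify the vertical space with $\mathfrak d$ by right translation. Replacing $(p,d)$ by $(ps^{-1},sd)$ changes this identification by the action of $s$.

The quadratic form therefore defines a metric on $Q$. It is invariant under the right action of $D$ and under the lifted local automorphisms. Finally, $M=Q/\Delta$. ∎

We use two instances.

**(a)** Let $S$ consist of the elements of $\mathbb R_{>0}\times(\mathbb C^*)^6$ that act on $V=\mathbb R\times\mathbb C^6$ with real determinant one. Put $D=S\ltimes V^*$, which has dimension $25$. The module $V\oplus V^*\oplus\mathfrak s$ has an invariant nondegenerate form.

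The field $\mathbb Q(2^{1/13})$ has one real place and six complex places. By Dirichlet's theorem, its positive units and its ring of integers give a cocompact lattice in $D$.

**(b)** Let $S=SL_n(\mathbb C)$ and $V=\mathbb C^n$. Put $D_j=SL_j(\mathbb C)\ltimes M_j(\mathbb C)$, where the action is left multiplication. If $\mathcal O$ is an order in a central division algebra of degree $j$ over $\mathbb Q(i)$, then $SL_1(\mathcal O)\ltimes\mathcal O$ is a cocompact lattice in $D_j$.

Embed $S$ in $D=D_n\times D_{n+1}$ by $s\mapsto(s,\operatorname{diag}({}^ts^{-1},1))$. As an $S$-module,
$$V\oplus\mathfrak d=V^{n+1}\oplus(V^*)^{n+1}\oplus\mathbb C^{n+1}\oplus\mathfrak{sl}_n\oplus\mathfrak{sl}_{n+1}.$$
This has an invariant nondegenerate form.

### Making a metric detect critical points

**Lemma 2.** *Let $(M,g)$ be compact. Let $f$ be a function on the universal cover $\widetilde M$ with $f\circ\gamma=e^{c(\gamma)}f$ for a homomorphism $c:\pi_1M\to\Bbbk$. There is a compact bundle $M'\to M$ with three-dimensional fibres, and a metric on $M'$, such that:*

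1. *No local isometry takes a point where $df=0$ to a point where $df\ne0$.*
2. *Local isometries of $M$ that multiply $f$ by a constant $e^s$ lift to local isometries of $M'$. Local isometries are transitive on each fibre.*

*Proof.* Let $b$ be a bi-invariant metric on $G=SL_2(\Bbbk)$. Its Ricci endomorphism is a nonzero scalar $\lambda$. Scale $b$ so that $\lambda$ is nowhere an eigenvalue of the Ricci endomorphism of $g$.

Let $e$ be the left-invariant null vector field given by the elementary matrix $E_{12}$, and put $\nu=b(e,\cdot)$. Let $R_s$ be right translation by the diagonal one-parameter subgroup, parametrized so that $R_s^*\nu=e^{-s/2}\nu$. On $\widetilde M\times G$ consider the Kerr–Schild metrics
$$g_t=g+b+tf\nu^2 .$$

Divide $G$ on the left by a cocompact lattice, and let $\gamma\in\pi_1M$ act by $(\gamma,R_{c(\gamma)})$. The metric $g_1$ descends to the compact quotient $M'$. Assertion 2 follows by using $R_s$ and left translations.

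The inverse metric is $g_0^{-1}-tf\,e\otimes e$. Hence the Ricci endomorphism of $g_t$ is a polynomial $\sum t^jr_j$ whose coefficients are invariant under left translations. Since $R_s^*g_t=g_{e^{-s}t}$, we have $R_s^*r_j=e^{-js}r_j$.

On left-invariant endomorphism fields of $\widetilde M\times G$, the eigenvalues of $R_s^*$ are $e^{ls/2}$ with $|l|\le2$. The value $l=-2$ occurs only for multiples of $\nu\otimes e$. The Ricci endomorphism of $g_1$ is therefore
$$\operatorname{Ric}_g\oplus(\lambda\operatorname{Id}+f_1\,\nu\otimes e)$$
for some function $f_1$.

Its generalized $\lambda$-eigenspace is the tangent space to the fibre. Thus every local isometry preserves the fibres and their second fundamental form. By the Koszul formula, this form is $-\frac12\nu^2\otimes\operatorname{grad}f$. It vanishes exactly where $df=0$. ∎

For the rest of the paper, fix $\varepsilon=(3+\sqrt5)/2$ and a lattice $\Lambda_0\subset\mathbb C^2$ preserved by $\operatorname{diag}(\varepsilon,\varepsilon^{-1})$. Such a lattice exists because this matrix is conjugate to an element of $SL_2(\mathbb Z)$.

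## 3. Proof of Theorem A

Everything in this section is real-analytic. As in [DG], we glue two charts by a rational translation.

### A manifold with an open orbit

For $\zeta=(\zeta_1,\zeta_2)\in\mathbb C^2\setminus\{0\}$, put
$$x_j=|\zeta_j|^2,\qquad f=x_1x_2,\qquad Z_j=\{\zeta_j\neq0\}.$$
Let $P_j=Z_j\times\mathbb R\times\mathbb C^2$, with coordinates $(\zeta,z^{(j)},\eta^{(j)})$. Form $P$ by gluing $P_1$ and $P_2$ over $Z_1\cap Z_2$ according to
$$(z^{(2)},\eta^{(2)})=(z^{(1)},\eta^{(1)})+\Phi(\zeta),\qquad \Phi=\Big(\frac1f,\frac{\zeta}{f^2}\Big).$$

Let $X=P\times\mathbb C^2$, with last coordinate $w$. An element $a\in(\mathbb C^*)^2$ acts in both charts by
$$\zeta_j\mapsto a_j\zeta_j,\quad z\mapsto|a_1a_2|^{-2}z,\quad \eta_j\mapsto a_j|a_1a_2|^{-4}\eta_j,\quad w_j\mapsto a_j^{-1}|a_1a_2|^{4}w_j .$$
This respects the gluing. These maps and the translations in $(z,\eta,w)$ generate a group $G$. It is transitive on $\{f\ne0\}$ and multiplies $f$ by positive constants.

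### A frame preserved up to constant matrices

For $v\in\mathbb C$, let $\partial_j(v)$ be the constant real vector field that moves $\zeta_j$ with velocity $v$. Let $E$ be the Euler field of $\mathbb C^2$. For $\{j,k\}=\{1,2\}$, write $\ell=\partial_j(v)x_j$ and set
$$A_j(v)=x_j^2\,\partial_j(v)-\tfrac27\,x_j\ell\,E,\qquad B_j(v)=x_j^2\,\partial_k(v).$$
Lift these fields to $P_j$ by keeping $(z^{(j)},\eta^{(j)})$ constant.

The two components of $\Phi$ are homogeneous of degrees $-4$ and $-7$. With $e_1,e_2$ the standard basis of $\mathbb C^2$, this gives
$$A_j(v)\Phi=\Big(\frac{\ell}{7x_k},\ \frac{v\,e_j}{x_k^2}\Big),\qquad
B_j(v)\Phi=\Big(x_j\,\partial_k(v)\frac1{x_k},\ \partial_k(v)\frac{\zeta}{x_k^2}\Big).\tag{1}$$
These expressions are analytic on $Z_k$, so the lifted fields extend to all of $P$.

**Claim.** *The fields $\partial_z$, $A_j(v)$ and $B_j(v)$, for $j=1,2$ and $v=1,i$, form a frame on $P$.*

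By symmetry it suffices to work on $P_1$. The form $d\eta^{(1)}$ kills $\partial_z$, $A_1$ and $B_1$. By (1), it sends $A_2(v)$ to $-ve_2/x_1^2$. It sends $B_2(v)$ to a vector with first component
$$-x_1^{-2}\big(v-4\zeta_1\operatorname{Re}(\bar\zeta_1v)/x_1\big).$$
The real-linear map in parentheses has eigenvalues $-3$ and $1$. Thus $d\eta^{(1)}$ is an isomorphism from the span of $A_2,B_2$ onto $\mathbb C^2$.

Next, $B_1(v)$ projects to $x_1^2\partial_2(v)$, and the $\zeta_1$-component of $A_1(v)$ is
$$x_1^2\big(v-\tfrac47\zeta_1\operatorname{Re}(\bar\zeta_1v)/x_1\big).$$
Here the eigenvalues are $3/7$ and $1$. So $A_1,B_1$ project to a frame of $Z_1$. Since $\partial_z$ is nonzero and projects to zero, the claim follows.

Adding the constant $w$-fields gives a frame of $X$ indexed by $\mathbb R\times\mathbb C^6$. Translations preserve it. The element $a$ multiplies its blocks by the following scalars.

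| Block | $\partial_z$ | $A_j$ | $B_j$ | $\partial_{w_j}$ |
|---|---|---|---|---|
| Scalar | $\lvert a_1a_2\rvert^{-2}$ | $a_j\lvert a_j\rvert^{-4}$ | $a_k\lvert a_j\rvert^{-4}$ | $a_j^{-1}\lvert a_1a_2\rvert^{4}$ |

The real determinant is $|a_1a_2|^{-2-6-6+14}=1$. Let $S$ be the group of instance (a). Then $G$ preserves the $S$-structure generated by this frame, together with the connection that makes the frame parallel.

### A compact quotient

Put $y_1=x_2z^{(2)}$ on $P_2$ and $y_2=-x_1z^{(1)}$ on $P_1$. On the overlap,
$$x_1y_1+x_2y_2=1.$$
This identity extends both functions analytically to $P$. The map $(\zeta,y)$ makes $X$ a principal bundle over the hypersurface defined by the identity. Its structure group $\mathbb C^4$ consists of the translations in $(\eta,w)$.

Let $X_+=\{y_1>0,\ y_2>0\}$. Its base is identified with $S^3\times\mathbb R_{>0}^2$ by
$$(\zeta,y)\mapsto\big((\sqrt{y_1}\,\zeta_1,\sqrt{y_2}\,\zeta_2),\,y\big).$$

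The elements $a=(\varepsilon^{m_1},\varepsilon^{m_2})$, with $m_j\in\mathbb Z$, fix the $S^3$-coordinate and multiply $y_j$ by $\varepsilon^{-2m_j}$. They preserve the lattice $\Lambda_0$ in each $(\eta_j,w_j)$-plane. Hence the subgroup $\Gamma=\mathbb Z^2\ltimes\Lambda_0^2$ of $G$ acts freely, properly and cocompactly on $X_+$. The quotient $Y$ is a $T^8$-bundle over $S^3\times T^2$.

The $13$-manifold $Y$ inherits the $S$-structure and its connection. Although $G$ does not preserve $X_+$, its elements induce local automorphisms of $Y$, and these are transitive on $\{f\ne0\}$. The set $\{f=0\}$ is the preimage of the two coordinate circles of $S^3$. It is exactly the set where $df=0$.

Apply Lemma 1 with instance (a), and then Lemma 2 with the pullback of $f$. The result is a closed pseudo-Riemannian manifold of dimension $13+25+3=41$. By the lifting statements, its local isometries are transitive on the preimage of $\{f\neq0\}$. By Lemma 2(1), this preimage is an entire orbit. ∎

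## 4. Proof of Theorem B

**Proposition 3.** *There is a compact complex manifold $Y$ with a holomorphic volume form, a holomorphic affine connection, and a holomorphic submersion onto a curve of genus six.*

This implies Theorem B as follows. After adding a one-form times the identity, we may assume that the connection preserves the volume form. Lemma 1 with instance (b) gives a compact holomorphic Riemannian manifold $M$ that submerses onto the curve.

Let $\alpha$ be the pullback to $M$ of a nonzero holomorphic one-form on the curve. It is closed, and it vanishes at some points but not at all points. Lemma 2, applied to $f=\exp\int\alpha$, gives a metric that is not locally homogeneous.

We now prove the proposition.

### Step 1. A family of tori with trivial canonical bundle

This step is a variant of Calabi's construction [Ca]; see also [Fe].

Let $\Sigma\subset\mathbb P^2$ be a smooth quintic that avoids $(0:0:1)$. Put $L=\mathcal O_\Sigma(1)$. Then $\deg L=5$, the genus is six, and $K_\Sigma=L^2$.

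Let $H$ be the space of complex $3\times2$ matrices. For $p\in\Sigma$, let $H_p\subset H$ consist of the matrices whose columns lie on the line $p$. The quotients $H/H_p$ form a rank-four bundle $\mathcal V$ with $\det\mathcal V=L^2$. Each $h\in H$ defines a section of $\mathcal V$.

Let $H_{\mathbb R}\subset H$ be the real eight-dimensional subspace of matrices whose upper square block has the form $\left(\begin{smallmatrix}a&b\\-\bar b&\bar a\end{smallmatrix}\right)$. Such a block is zero or invertible. The upper block of a nonzero element of $H_p$ has rank one. Thus $H_{\mathbb R}\to\mathcal V_p$ is an isomorphism for every $p$.

A lattice $\Lambda\subset H_{\mathbb R}$ therefore gives a compact complex manifold $\mathcal V/\Lambda$. Its canonical bundle is the pullback of $K_\Sigma\otimes(\det\mathcal V)^{-1}$, so it is trivial.

We need one more property:

$(*)$ *At every point of $\Sigma$, a section $h\in H$ is determined by its one-jet.*

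Indeed, let $\zeta(u)\in\mathbb C^3$ be a local lift of $\Sigma$. A section that vanishes at $u_0$ is $\zeta(u_0)\otimes c$ with $c\in\mathbb C^2$. Its derivative there is the class of $-\zeta'(u_0)\otimes c$, which is nonzero when $c\neq0$. These derivatives span a rank-two subbundle $\mathcal V_0\subset\mathcal V$.

### Step 2. A principal bundle with very negative Atiyah bundle

Let $Z\subset\mathbb C^3\setminus\{0\}$ be the cone over $\Sigma$, and let $m\geq2$ be an integer, to be taken large. Local sections of $L^{-m}$ are functions on $Z$ that are homogeneous of degree $-m$.

Choose Čech cocycles $\varphi^1,\dots,\varphi^r$ representing a basis of $H^1(\Sigma,L^{-m})$. Use them as the transition functions of a principal $\mathbb C^r$-bundle $P\to Z$. The scaling action of $t\in\mathbb C^*$ lifts to $P$, multiplying the fibre coordinates by $t^{-m}$. Thus $P\to\Sigma$ is a principal bundle with group $J=\mathbb C^*\ltimes\mathbb C^r$.

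Put $\mathcal A=TP/J$ and $\mathcal T=TZ/\mathbb C^*$. These are vector bundles on $\Sigma$, with exact sequences
$$0\to(L^{-m})^{\oplus r}\to\mathcal A\to\mathcal T\to0,\qquad 0\to\mathcal O\to\mathcal T\to T\Sigma\to0.\tag{2}$$
Let $\mathcal A'=\ker(\mathcal A\to T\Sigma)$.

**Claim.** *A line bundle $\mathcal M$ with a nonzero map to $\mathcal A$ has degree at most $-5m$.*

This is clear if the map lands in $(L^{-m})^{\oplus r}$. Otherwise it induces a nonzero section $\xi$ of $\mathcal T\otimes\mathcal M^{-1}$. Differentiation along $\xi$ is an operator
$$\xi:L^{-m}\to L^{-m}\otimes\mathcal M^{-1}$$
of order at most one. It is nonzero, because the Euler field acts by $-m\neq0$.

The fact that $\xi$ lifts to $\mathcal A$ says exactly that each $\xi\varphi^i$ is a coboundary. So $\xi$ induces the zero map on $H^1$. By Serre duality, its adjoint kills $H^0(K_\Sigma\otimes L^m\otimes\mathcal M)$.

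A nonzero operator of order at most one between line bundles on a connected curve has kernel of dimension at most one. Riemann–Roch now gives $5+5m+\deg\mathcal M\le1$, which proves the claim.

Write $\mu_{\min}$ for the least slope of a nonzero quotient bundle. We use two standard facts about bundles on $\Sigma$. First, $\mu_{\min}$ is additive under tensor products. Second, $H^1(\mathcal E)=0$ whenever $\mu_{\min}(\mathcal E)>\deg K_\Sigma=10$.

By the claim, a subbundle of $\mathcal A$ has no sections after twisting by a line bundle of degree $5m-1$. By Riemann–Roch, its slope is at most $6-5m$. Together with (2), this gives
$$\mu_{\min}(\mathcal A^*),\ \mu_{\min}(\mathcal A'^*)\ge5m-6,\qquad \mu_{\min}(\mathcal A')\ge-5m.\tag{3}$$

### Step 3. A connection on $P$

Consider the $J$-invariant affine connections on $P$ for which the covariant derivative of a vertical field along a vertical field is vertical. Here "vertical" refers to $P\to\Sigma$. Such connections exist locally over $\Sigma$, where $P$ is a product. They form a torsor under
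$$\ker\big(\mathcal A^*\otimes\mathcal A^*\otimes\mathcal A\to\mathcal A'^*\otimes\mathcal A'^*\otimes T\Sigma\big).$$

This kernel has a filtration with quotients $\mathcal A^*\otimes\mathcal A^*\otimes\mathcal A'$, $\mathcal A^*$ and $\mathcal A'^*$. By (3), each has $\mu_{\min}\ge5m-12$. For large $m$ the kernel therefore has no $H^1$, and a global connection of this kind exists. Symmetrizing makes it torsion-free.

If $u$ is a local coordinate on $\Sigma$, its Hessian on $P$ vanishes on pairs of vertical vectors. So there is a local section $\gamma$ of $\mathcal A^*$ with
$$\operatorname{Hess}u(a,a)=\gamma(a)\,du(a).\tag{4}$$

### Step 4. A connection on $X=P\times_\Sigma\mathcal V$

We seek a torsion-free connection on $X$ that is invariant under $J$ and under translation by $H$. In a local trivialization of $\mathcal V$, we require its geodesics $(p(t),v(t))$ to consist of a geodesic $p(t)$ of $P$ and a solution of
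$$\ddot v=\beta(\dot p)\,\dot v+\delta(\dot p,\dot p)\,v.\tag{5}$$
Here $\beta$ and $\delta$ are local sections of $\mathcal A^*\otimes\operatorname{End}\mathcal V$ and $\operatorname{Sym}^2\mathcal A^*\otimes\operatorname{End}\mathcal V$.

These equations are quadratic in the velocities, so they define a $J$-invariant connection. Their form does not depend on the trivialization, and the difference of two coefficients $\beta$ is tensorial.

Since (5) is linear in $v$, the connection is $H$-invariant exactly when $v=h(u(p(t)))$ is a solution for every $h\in H$. By (4), this condition reads
$$du(a)^2h''+\gamma(a)\,du(a)\,h'=du(a)\,\beta(a)h'+\delta(a,a)h\tag{6}$$
for all $a\in\mathcal A$ and $h\in H$.

By $(*)$, there are local holomorphic matrices $C_0,C_1$ such that $h''=C_1h'+C_0h$ for all $h\in H$. Hence $\beta=\gamma\operatorname{Id}+C_1du$ and $\delta=C_0du^2$ solve (6) locally.

The difference of two solutions satisfies
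$$du(a)\,\beta(a)h'+\delta(a,a)h=0.$$
Taking $h$ to vanish at the given point shows that $\beta$ kills $\mathcal V_0$. Conversely, if $\beta$ kills $\mathcal V_0$, then the first term depends only on the value of $h$, and the equation determines a unique $\delta$.

The solutions of (6) thus form a torsor under
$$\mathcal A^*\otimes\operatorname{Hom}(\mathcal V/\mathcal V_0,\mathcal V).$$
The second factor does not depend on $m$. By (3), this bundle has no $H^1$ for large $m$. The required connection therefore exists globally.

### Step 5. A compact quotient

Give $X\times\mathbb C^r$ the product of this connection with the flat one. Let $t\in\mathbb C^*$ act on the new factor by $t^m$. Then $X\times\mathbb C^r\to\mathcal V$ is a principal bundle with group
$$\widehat J=\mathbb C^*\ltimes(\mathbb C^r\times\mathbb C^r),$$
and $\widehat J\times H$ preserves the connection.

The element $t=\varepsilon^{1/m}$ and the translations $\Lambda_0^r$ generate a cocompact lattice $\Gamma\subset\widehat J$. Let $Y$ be the quotient of $X\times\mathbb C^r$ by $\Gamma\times\Lambda$. It is a bundle over $\mathcal V/\Lambda$ with compact fibres, and it inherits the connection.

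The adjoint action of $\widehat J$ has complex determinant one, so the relative canonical bundle of $Y\to\mathcal V/\Lambda$ is trivial. By Step 1, $K_Y$ is trivial. This proves Proposition 3 and Theorem B. ∎

## 5. Proof of Theorem C

The plan is to show that a non-open orbit makes $\omega$ exact on the open orbit, with a primitive whose singularities do not contribute to Stokes' formula. The cohomological step is inspired by Goldman–Hirsch [GH] and Benoist–Labourie [BL].

### Preliminaries

Include $\omega$ in $\phi$. Let $F^k\to M$ be the bundle of holomorphic $k$-frames, with structure group $D^k$. For large $k$, the prolongation of $\phi$ is an equivariant holomorphic map $\phi_k$ from $F^k$ to a quasi-projective $D^k$-variety.

We use two standard properties of analytic rigid structures [Gr, DAG]; see [D4] for the holomorphic setting.

- Germs of Killing fields form a locally constant sheaf of finite-dimensional Lie algebras.
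- Fix $x_0\in M$ and frames $b_0\in F^k$ over it. For all large $k$, taking jets identifies the group of germs of isometries fixing $x_0$ with the algebraic group $H=\operatorname{Stab}_{D^k}\phi_k(b_0)$. Its Lie algebra $\mathfrak h$ consists of the Killing germs that vanish at $x_0$.

Let $U$ be the set where the Killing fields span the tangent space. Its complement is a proper analytic subset. So $U$ is connected, and local isometries are transitive on it.

Suppose that there is a point $p\notin U$. Choose a coordinate ball $V$ around $p$ and a point $x_0\in V\cap U$. Let $\mathfrak g$ be the Killing algebra on $V$. Take $k$ large enough that the second property holds for both $k-1$ and $k$, and put
$$B=\{b\in F^k|_U:\ \phi_k(b)=\phi_k(b_0)\}.$$

This is a principal $H$-bundle over $U$, on which germs of isometries act simply transitively. The invariant holomorphic forms on $B$ are therefore identified with the Chevalley–Eilenberg complex $\Lambda^\bullet\mathfrak g^*$.

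The canonical one-form of $F^k$ is injective on $TB$, because $B\to F^{k-1}$ is an immersion. Its components therefore span $\mathfrak g^*$. Consequently:

$(**)$ *Over any coordinate ball $W$, an invariant form on $B$ is the restriction of a form on $W\times D^k$ whose coefficients are regular functions on $D^k$.*

Write $H=N\rtimes R$, with $N$ unipotent and $R$ reductive. The action of $H$ on $\mathfrak g$ is algebraic. It is also faithful, since an isometry that fixes $x_0$ and commutes with a transitive algebra is the identity.

The Killing form $\kappa$ of $\mathfrak g$ is thus negative definite on a compact real form of $\mathfrak r$, hence nondegenerate on $\mathfrak r$. The ideal $\mathfrak n$ acts trivially on the composition factors of the $H$-module $\mathfrak g$. Therefore $\mathfrak n=\ker(\kappa|_{\mathfrak h})$.

### Step 1. The pullback of $\omega$ to $B/R$ has an invariant primitive

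For $x\in V$, define $\Omega_x\in\Lambda^n\mathfrak g^*$ by
$$\Omega_x(\xi_1,\dots,\xi_n)=\omega(\xi_1(x),\dots,\xi_n(x)).$$
Since $p\notin U$, we have $\Omega_x\to0$ as $x\to p$.

For $x\in V\cap U$, let $\mathfrak h_x$ be the isotropy algebra and put $\mathfrak n_x=\ker(\kappa|_{\mathfrak h_x})$. Let $s=\dim R$. The form $\kappa$ defines a volume form on $\mathfrak h_x/\mathfrak n_x$, up to sign. Extend its pullback to an $s$-form $\tau_x$ on $\mathfrak g$, and put
$$\Omega'_x=\Omega_x\wedge\tau_x .$$
This does not depend on the extension. It is a top-degree form on $\mathfrak g/\mathfrak n_x$, invariant under $\mathfrak n_x$, so it is closed.

Fix a Hermitian norm on $\mathfrak g$. Extend by orthogonal projection onto the orthogonal complement of $\mathfrak n_x$ in $\mathfrak h_x$. If $(v_i)$ is an orthonormal basis of this complement, then $|\tau_x|^2=|\det\kappa(v_i,v_j)|$, which is bounded independently of $x$. Thus $\Omega'_x\to0$ as $x\to p$.

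At nearby points of $V\cap U$, the forms $\pm\Omega'_x$ differ by inner automorphisms of $\mathfrak g$. These act trivially on $H^\bullet(\mathfrak g)$. Since $V\cap U$ is connected, the class $[\Omega'_x]$ is constant up to sign. It tends to zero, so it is zero.

Write $\Omega'_{x_0}=d\beta$. The form $\Omega'_{x_0}$ is invariant under the identity component $R^0$, so by reductivity we may take $\beta$ to be $R^0$-invariant.

Let $\iota$ be contraction with the element of $\Lambda^s\mathfrak r$ for which $\iota\Omega'_{x_0}=\Omega_{x_0}$. Because $\mathfrak r$ is unimodular, $d\iota=(-1)^s\iota d$ on $R^0$-invariant forms. Average $(-1)^s\iota\beta$ over the finite group $R/R^0$. We obtain an $R$-invariant form $\eta\in\Lambda^{n-1}\mathfrak g^*$, annihilated by contraction with $\mathfrak r$, such that $d\eta=\Omega_{x_0}$.

Thus $\eta$ descends to a holomorphic form on $B/R$ whose differential is the pullback of $\omega$.

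### Step 2. A section of $B/R$ with controlled singularities

A form is *semi-meromorphic* if near every point of $M$ it is a smooth form divided by a holomorphic function that is not identically zero. We construct a smooth section $\sigma$ of $B/R$, over a dense open set, for which $\sigma^*\eta$ is semi-meromorphic.

*Barycentres.* Given $n_1,\dots,n_l\in N$ and scalars $t_i$ with sum one, there is a unique $n\in N$ with
$$\sum t_i\log(n^{-1}n_i)=0,$$
and it depends polynomially on the data. To see this, solve the equation modulo the centre by induction, and then correct by a central element.

This barycentre commutes with left translations and automorphisms of $N$, and it ignores points of weight zero. It is therefore well defined on the fibres of $B/R$, which are copies of $H/R\simeq N$.

*Local sections.* Let $W\subset M$ be a coordinate ball and $\mathcal K$ its field of meromorphic functions. Evaluated on the coordinate frame, $\phi_k$ maps $W\cap U$ into the orbit $D^k\cdot\phi_k(b_0)$. It thus defines a $\mathcal K$-point of that orbit.

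This point lifts to $D^k$ over a finite extension of $\mathcal K$. The lift gives a finitely-valued holomorphic section of $B$ outside a proper analytic subset of $W$. The equally weighted barycentre of its values is a single-valued holomorphic section $\sigma_W$ of $B/R$. Locally, $\sigma_W$ lifts to a section of $B$ whose coordinates are algebraic over $\mathcal K$.

*Gluing.* Choose a finite cover by such balls $W_i$ and a subordinate smooth partition of unity $\chi_i$. Let $\sigma$ be the barycentre of the sections $\sigma_{W_i}$ with weights $\chi_i$.

Near a given point of $M$, first replace the relevant $\chi_i$ by independent variables $t_i$ with sum one. If $b(x)$ is an algebraic lift of one of the sections, then the barycentre lifts to $b(x)\,n(x,t)$. Here $n(x,t)\in N$ is polynomial in $t$, with coefficients that are algebraic over the meromorphic functions of $x$.

By $(**)$, the pullback of $\eta$ is a form in $(x,t)$ that is polynomial in $t$ with algebraic coefficients. These coefficients do not depend on the lift, so they are single-valued and holomorphic outside an analytic subset.

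Such a function is meromorphic. Indeed, after multiplication by the leading coefficient of its equation it is locally bounded, and Riemann's extension theorem applies. Substituting $t_i=\chi_i$ shows that $\sigma^*\eta$ is semi-meromorphic.

### Step 3. Stokes' formula

The form $\alpha=\sigma^*\eta\wedge\bar\omega$ is semi-meromorphic of bidegree $(n-1,n)$. Where it is defined,
$$\partial\alpha=d\alpha=\omega\wedge\bar\omega.$$

By Herrera and Lieberman [HL], a semi-meromorphic form has a canonical principal value current. It is defined locally by integrating over $\{|h|>\epsilon\}$, where $h$ is a denominator, and letting $\epsilon\to0$. Moreover,
$$\partial\operatorname{PV}(\alpha)=\operatorname{PV}(\partial\alpha),$$
that is, residues occur only for $\bar\partial$; see also [AW]. Testing against the constant function $1$ on the compact manifold $M$ gives
$$\int_M\omega\wedge\bar\omega=\langle\partial\operatorname{PV}(\alpha),1\rangle=0 .$$
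This contradicts $\omega\not\equiv0$. Hence $U=M$. ∎
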